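# Every two-phase point of the p-Laplace Bernoulli problem is regular

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<\infty$ and in every dimension, we prove that sign-changing entire Lipschitz viscosity solutions of the two-phase Bernoulli problem for the $p$-Laplacian are one-dimensional. We deduce that both free boundaries of a Lipschitz solution are $C^{1,1/2}$ near every two-phase point, including every branch point. The estimates are uniform, and the exponent is optimal even for minimizers. This answers a question of Bayrami and Fotouhi.

## 1. Introduction

Fix $n\ge2$, $1<p<\infty$ and $\lambda_\pm>0$. For a continuous function $u$ on an open set $D\subset\mathbb R^n$, put $u^\pm=\max(\pm u,0)$, $\Omega^\pm=\{u^\pm>0\}$ and $\Gamma=\partial\Omega^+\cap\partial\Omega^-$, with boundaries taken in $D$. Points of $\Gamma$ are called *two-phase points*. Minimizers of
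$$J(u)=\int_D|\nabla u|^p+(p-1)\lambda_+^p\chi_{\{u>0\}}+(p-1)\lambda_-^p\chi_{\{u<0\}}$$
are locally Lipschitz viscosity solutions [BF1, Theorem 1.2 and Lemma 3.1] of
$$\begin{cases}\Delta_pu=0&\text{in }\Omega^+\cup\Omega^-,\\ |\nabla u^\pm|=\lambda_\pm&\text{on }\partial\Omega^\pm\setminus\Gamma,\\ |\nabla u^+|^p-\lambda_+^p=|\nabla u^-|^p-\lambda_-^p\ge0&\text{on }\Gamma.\end{cases}\tag{1.1}$$
Below, *solution* means viscosity solution of (1.1). The *two-plane solutions* are
$$H_{\alpha,e}(x)=\alpha(x\cdot e)^+-\beta(x\cdot e)^-,\qquad |e|=1,\quad \alpha^p-\lambda_+^p=\beta^p-\lambda_-^p\ge0.\tag{1.2}$$

### Previous results

For $p=2$, De Philippis, Spolaor and Velichkov [DSV1] proved that the free boundaries of minimizers are $C^{1,\eta}$ near every two-phase point. Their classification of blow-ups uses monotonicity formulas. Still for $p=2$, Ferreri and Velichkov [FV] obtained the sharp exponent $1/2$ in a closely related two-phase problem, and planar branch points are studied in [DSV2, FSV].

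For $p\neq2$, the best results we know are due to Bayrami and Fotouhi. In [BF1] they proved regularity at flat two-phase points. In [BF2], adapting work of De Silva and Savin [DS], they proved the following.

* An entire Lipschitz solution is a two-plane solution, up to translation, provided $\{u=0\}$ has measure zero near some two-phase point.
* For minimizers, $\partial\Omega^\pm$ are $C^{1,\eta}$ for all $\eta<1/3$ near those two-phase points at which $\{u=0\}$ has lower density zero.

They left open whether singular branch points exist. Other nonlinear two-phase results [DK, DS, FL2] treat $\{u\le0\}$ as a single phase and do not address this question.

### New results

We remove both hypotheses on the zero set, remove minimality from the regularity theorem, and obtain the optimal exponent.

**Theorem 1.** Let $u$ be a globally Lipschitz solution in $\mathbb R^n$ that takes both signs. Then
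$$u(x)=\alpha(x\cdot e-a)^+-\beta(x\cdot e-b)^-,\qquad b\le a,\tag{1.3}$$
with $\alpha,\beta,e$ as in (1.2), and $(\alpha,\beta)=(\lambda_+,\lambda_-)$ if $b<a$.

The sign change is necessary, as the singular one-phase cone of [DJ] shows. We do not assume that $\Gamma\ne\emptyset$.

**Theorem 2.** For every $L$ there are $r_0,C>0$, depending only on $n,p,\lambda_\pm,L$, with the following property. Let $u$ be an $L$-Lipschitz solution in $B_1$ that takes both signs in $B_{r_0}$; this holds in particular if $0\in\Gamma$. Then, after a rotation,
$$\Omega^+=\{x_n>f_+(x')\},\qquad \Omega^-=\{x_n<f_-(x')\}\qquad\text{in }B_{2r_0},$$
where $f_-\le f_+$ and
$$\|f_\pm\|_{C^{1,1/2}}+\|\nabla u\|_{C^{0,1/2}(\Omega^\pm\cap B_{2r_0})}\le C.$$

**Theorem 3.** For every $n$ and $p$ there is a minimizer in a ball, with $\lambda_\pm=1$, for which $f_-=-f_+$ and $f_+(x')=(c+o(1))(x_1^-)^{3/2}$ as $x'\to0$, with $c>0$. Thus the exponent in Theorem 2 is optimal.

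By Theorem 2, near any singular point of $\partial\Omega^+$ or $\partial\Omega^-$, a minimizer is, up to sign, a one-phase minimizer. The recent one-phase estimate of De Rosa, Neumayer and Yu [DNY] therefore applies to the whole two-phase free boundary: the singular set is empty if $n=2$, and has Hausdorff dimension less than $n-2$ if $n\geq3$. Our three theorems use neither [DNY] nor [BF2].

### Method

The main new step concerns entire solutions with $|\nabla u^\pm|\le\lambda_\pm$. We show that the functions
$$w_\pm=u^\pm/\lambda_\pm-\operatorname{dist}(\cdot,\Omega^\pm)$$
are $p$-subharmonic and satisfy $w_+\le-w_-$. An affine function then fits between them, and this forces both to be affine.

The subharmonicity is a weak form of the known mean convexity of the zero set of entire one-phase solutions (see [CJK]). The separation argument is modelled on the strong half-space theorem for minimal surfaces [HM]. For larger gradients we follow the strategy of [DS], with a shorter argument based on Hopf's lemma. The reduction to a thin two-membrane problem by a hodograph transform follows [DSV2, FV].

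## 2. Preliminaries

Constants may depend on $n,p,\lambda_\pm,L$. We write $u_{y,r}(x)=u(y+rx)/r$, $B_r^+=B_r\cap\{x_n>0\}$ and $B_r'=B_r\cap\{x_n=0\}$. We fix $N\ge1$ with $(p-1)N>n-1$.

### 2.1. Definitions and quoted results

We use the definition of [BF1, §3]. A *comparison function* is a continuous $Q$ such that each set $\{\pm Q>0\}$ has smooth boundary, and $Q$ is $C^2$ in that set and $C^1$ up to its boundary. A continuous $u$ is a *solution* if it is $p$-harmonic in $\Omega^\pm$ and the following conditions hold, both for $u$ and, with $\lambda_\pm$ interchanged, for $-u$.

* **(V1)** If $Q$ touches $u$ from above at $x\in\partial\Omega^+$, then $|\nabla Q^+(x)|\ge\lambda_+$.
* **(V2)** Suppose $Q$ touches $u$ from below at $x\in\partial\Omega^+$. If $x\notin\Gamma$, then $|\nabla Q^+(x)|\le\lambda_+$. If $x\in\Gamma$, then $|\nabla Q^+(x)|^p-|\nabla Q^-(x)|^p\le\lambda_+^p-\lambda_-^p$.

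We use two published improvement-of-flatness results.

**(F1)** [BF1, Theorem 4.1]. Given $\gamma\in(0,1/2)$ and $L$, there are $\varepsilon_0,\rho\in(0,1)$ and $C$ with the following property. If $u$ is a solution in $B_1$, $0\in\Gamma$, $\alpha\le L$ and $\|u-H_{\alpha,e}\|_{L^\infty(B_1)}\le\varepsilon\le\varepsilon_0$, then some two-plane solution $H_{\alpha',e'}$ satisfies
$$\|u_{0,\rho}-H_{\alpha',e'}\|_{L^\infty(B_1)}\le\rho^\gamma\varepsilon,\qquad|\alpha'-\alpha|+|e'-e|\le C\varepsilon.$$

**(F2)** [FL1, §6]. There are $\varepsilon_0,\rho\in(0,1)$ and $C$ with the following property. Let $v\ge0$ be a solution in $B_1$ with $\lambda_+=1$ and $0\in\partial\{v>0\}$. If $(x_n-\varepsilon)^+\le v\le(x_n+\varepsilon)^+$ with $\varepsilon\le\varepsilon_0$, then
$$(x\cdot\nu-\rho\varepsilon/2)^+\le v\le(x\cdot\nu+\rho\varepsilon/2)^+\quad\text{in }B_\rho$$
for a unit vector $\nu$ with $|\nu-e_n|\le C\varepsilon$.

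We also use the comparison principle and interior $C^{1,\kappa}$ estimates for $\Delta_p$. Continuous weak and viscosity subsolutions coincide, and only test functions with nonzero gradient need be considered [JLM]. Three further standard facts concern a nonconstant affine function $\ell$.

**(P1)** If $w$ is Lipschitz, then $-\Delta_pw=\operatorname{div}(A(x)\nabla(\ell-w))$ with $A$ bounded and uniformly elliptic.

Indeed, $A$ is the average of the derivative of $\xi\mapsto|\xi|^{p-2}\xi$ over the segment from $\nabla\ell$ to $\nabla w$. The average of $|\xi|^{p-2}$ on this segment is bounded above and below, because $\nabla\ell\ne0$ and $p>1$.

**(P2)** Let $w$ be Lipschitz and $p$-subharmonic in $\{x_n<0\}$, with $w\le\ell$. Then either $w\equiv\ell$, or $\ell-w\ge c|x_n|$ near $0$ for some $c>0$.

This follows from (P1), the strong maximum principle, and the Hopf barriers $\ell-\varepsilon(|x-x_0|^{-k}-1)$ with $k$ large and $\varepsilon$ small.

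**(P3)** If $\Delta_pw=0$ and $|w-\ell|\le\delta r$ in $B_r(x)$, with $\delta/|\nabla\ell|$ small, then $|\nabla w(x)-\nabla\ell|\le C\delta$.

Indeed, by interpolation $\nabla w$ is close to $\nabla\ell$ in $B_{r/2}(x)$, so Schauder estimates apply to $w-\ell$.

### 2.2. Flat solutions

Let $v$ be as in (F2), with $\varepsilon$ small. Iterate (F2) at each free boundary point $z\in B_{3/4}$. This gives a unit vector $\nu_z$, with $|\nu_z-e_n|\le C\varepsilon$, such that $v$ lies between the functions $((x-z)\cdot\nu_z\pm C\varepsilon r^{1+\kappa})^+$ in $B_r(z)$ for $r\le1/4$. Hence $\nu_z$ is Hölder continuous in $z$. Applying (P3) in the largest available balls inside $\{v>0\}$, we obtain:

**(F2′)** $\nabla v$ extends continuously to $\overline{\{v>0\}}\cap B_{1/2}$. There $|\nabla v-e_n|\le C\varepsilon$, and $|\nabla v|=1$ on the free boundary.

The two-phase counterpart is derived as in [DSV1, BF1]. We include the proof because we need it for viscosity solutions.

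**Lemma 4.** Given $\gamma\in(0,1/2)$ and $L$, there are $\varepsilon_\gamma>0$ and $C$ with the following property. Let $u$ be a solution in $B_1$ with $\|u-H_{\alpha,e_n}\|_{L^\infty(B_1)}\le\varepsilon\le\varepsilon_\gamma$ and $\alpha\le L$. Then $\nabla u^\pm$ extends continuously to $\overline{\Omega^\pm}\cap B_{1/2}$, and (1.1) holds pointwise in $B_{1/2}$. On these sets,
$$|\nabla u^+-\alpha e_n|\le C\varepsilon,\qquad|\nabla u^-+\beta e_n|\le C\varepsilon,\tag{2.1}$$
$$|\nabla u^\pm(x)-\nabla u^\pm(y)|\le C\varepsilon|x-y|^\gamma\qquad\text{whenever }y\in\Gamma.\tag{2.2}$$

*Proof.* We first prove a claim: if a solution $U$ in $B_1$ has no two-phase points and $|U^+-ax_n^+|\le\delta$, with $a\ge\lambda_+$ and $\delta>0$ small, then $a\le\lambda_++C\delta$.

The function
$$\varphi=ax_n+32\delta(Nx_n^2-Nx_n-|x'|^2)$$
satisfies $\Delta_p\varphi>0$, $\nabla\varphi\ne0$ and $\varphi\le ax_n^+-32\delta|x|^2$ in $\overline B_{1/2}$. So the maximum of $\varphi-U^+$ over $\overline B_{1/2}$ is attained in $\overline B_{1/4}$, necessarily on $\partial\{U>0\}$. Condition (V2) at that point proves the claim.

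Now iterate (F1) at $y\in\Gamma\cap B_{3/4}$. We obtain $H_y=H_{\alpha_y,e_y}(\cdot-y)$ with
$$|\alpha_ye_y-\alpha e_n|\le C\varepsilon,\qquad|u-H_y|\le C\varepsilon r^{1+\gamma}\ \text{ in }B_r(y),\quad r\le1/4.$$
Comparing two such expansions gives $|\alpha_ye_y-\alpha_{\tilde y}e_{\tilde y}|\le C\varepsilon|y-\tilde y|^\gamma$.

Let $x\in(\overline{\Omega^+}\cap B_{1/2})\setminus\Gamma$ and $r=\min(\operatorname{dist}(x,\Gamma),1/8)$. If $r<1/8$, let $H=H_y$ for a nearest point $y\in\Gamma$. Otherwise let $H=H_{\alpha,e_n}$. Write $H^+=\ell^+$ with $\ell$ affine. With $\delta=C\varepsilon r^\gamma$,
$$|u-H|\le\delta r,\qquad(\ell-\delta r)^+\le u^+\le(\ell+\delta r)^+\qquad\text{in }B_r(x).$$

If $B_{r/8}(x)\subset\Omega^+$, apply (P3). Otherwise choose $z\in\partial\Omega^+\cap B_{r/8}(x)$, so that $|\ell(z)|\le C\delta r$. The claim, applied to $u_{z,r/2}$, gives $\lambda_+\le|\nabla\ell|\le\lambda_++C\delta$. Hence (F2′) applies to $u^+_{z,r/2}/\lambda_+$.

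In both cases $\nabla u^+$ is continuous in $\overline{\Omega^+}$ near $x$, and $|\nabla u^+(x)-\nabla\ell|\le C\varepsilon r^\gamma$. The assertions for $u^+$ follow, with $\nabla u^+(y)=\alpha_ye_y$ on $\Gamma$. The argument for $u^-$ is the same. ∎

### 2.3. The hodograph transform

Let $u$ be as in Lemma 4, with $\varepsilon$ small. By (2.1), the identities
$$u^\pm(x',\pm h_\pm(x',t))=\lambda_\pm t,\qquad t>0,$$
define functions $h_\pm\in C^1(\overline{B^+_{1/8}})$. Their gradients lie in a fixed compact convex set $K\subset\{\xi_n>0\}$. In $B_{1/8}$ the phases are $\{x_n>f_+\}$ and $\{x_n<f_-\}$, where $f_\pm=\pm h_\pm(\cdot,0)$.

In these variables the energy density of each phase is $\lambda_\pm^pF(\nabla h_\pm)$, where
$$F(\xi)=(1+|\xi'|^2)^{p/2}\xi_n^{1-p}+(p-1)\xi_n.$$
We have $D^2F>0$ on $\{\xi_n>0\}$. Indeed, $G(s,t)=s^pt^{1-p}$ is convex with $G_s,G_{tt}>0$, and $\sqrt{1+|\xi'|^2}$ has positive definite Hessian.

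Write $F_n=\partial F/\partial\xi_n$. Since $-\lambda_\pm^pF_n(\nabla h_\pm)=(p-1)(|\nabla u^\pm|^p-\lambda_\pm^p)$, problem (1.1) becomes
$$\begin{cases}\operatorname{div}DF(\nabla h_\pm)=0&\text{for }t>0,\\ \sigma:=-\lambda_+^pF_n(\nabla h_+)=-\lambda_-^pF_n(\nabla h_-)\ge0&\text{for }t=0,\\ h_++h_-\ge0,\qquad\sigma\,(h_++h_-)=0&\text{for }t=0.\end{cases}\tag{2.3}$$

**Lemma 5.** Let $h_\pm\in C^1(\overline{B_1^+})$ solve (2.3), with gradients in $K$. Suppose that either $\sigma\equiv0$ or $h_++h_-\equiv0$ on $B_1'$. Then $\|\nabla h_\pm\|_{C^2(B_{3/4}^+)}\le C$.

If moreover $(\ell_+,\ell_-)$ is an affine solution of (2.3) with gradients in $K$, satisfying the same alternative, then
$$\sum_\pm\|D^2h_\pm\|_{L^\infty(B^+_{1/2})}\le C\sum_\pm\|h_\pm-\ell_\pm\|_{L^2(B_1^+)}.$$
The corresponding estimates hold in interior balls.

*Proof.* In the first case each $h_\pm$ solves a homogeneous conormal problem. In the second case, extend $h_+$ to $t<0$ by $-h_-(x',-t)$. The resulting Lipschitz function $h$ is a weak solution of $\operatorname{div}(\mu DF(\nabla h))=0$, where $\mu=\lambda_\pm^p$ for $\pm t>0$.

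In either case the tangential difference quotients are bounded solutions of a uniformly elliptic linear problem of the same type. The De Giorgi–Nash and Caccioppoli estimates give
$$\int_{B_r(X)\cap\{t>0\}}|\nabla\nabla'h_\pm|^2\le Cr^{n-2+2\kappa}$$
locally, for some $\kappa>0$. The equation bounds $\partial_t^2h_\pm$ by the other second derivatives. By Morrey's lemma, $\nabla h_\pm$ is $C^\kappa$ up to $\{t=0\}$.

Schauder estimates for conormal problems and for transmission problems across a hyperplane [LU, Chapter III] now apply to the difference quotients. Bootstrapping gives the first assertion.

The differences $h_\pm-\ell_\pm$ solve a homogeneous linear problem of the same type. Its coefficients $\int_0^1D^2F(\nabla\ell_\pm+s\nabla(h_\pm-\ell_\pm))\,ds$ are bounded in $C^2$. The same linear estimates give the second assertion. ∎

## 3. Limits with small gradient

Throughout this section, $u_k$ are $L$-Lipschitz solutions in balls $B_{R_k}$, with $R_k\to\infty$ and phases $\Omega_k^\pm$. We assume that, locally uniformly in $\mathbb R^n$,
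$$u_k\to u,\qquad\operatorname{dist}(\cdot,\Omega_k^\pm)\to\operatorname{dist}(\cdot,E^\pm),\tag{3.1}$$
where $E^\pm$ are nonempty closed sets. If $\operatorname{dist}(0,\Omega_k^\pm)$ are bounded, (3.1) holds along a subsequence.

Clearly $u$ is $p$-harmonic in $\{u\ne0\}$, $\{u^\pm>0\}\subset E^\pm$, and $u^\pm=0$ on $E^\mp$. We keep track of $E^\pm$ because no nondegeneracy is assumed. Set
$$w_\pm=u^\pm/\lambda_\pm-\operatorname{dist}(\cdot,E^\pm).$$

**Lemma 6.** If $\operatorname{Lip}(u^+)\le\lambda_+$, then $w_+$ is $1$-Lipschitz and $p$-subharmonic in $\mathbb R^n$.

*Proof.* Write $w=w_+$, $E=E^+$, $v_k=u_k^+/\lambda_+$ and $\Omega_k=\Omega_k^+$. The function $w$ vanishes on $\partial E$ and is $1$-Lipschitz on $E$ and on its complement. So it is $1$-Lipschitz.

Suppose a smooth $\psi$ touches $w$ from above at $x_0$, with $\nabla\psi(x_0)\ne0$ and $\Delta_p\psi(x_0)<0$. Then $w(x_0)\le0$, since $w$ is $p$-harmonic where it is positive. Let $y_0$ be a point of $E$ nearest to $x_0$. Then $w(y_0)=0=w(x_0)+|x_0-y_0|$. For $y$ near $y_0$,
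$$w(y)\le w(y+x_0-y_0)+|x_0-y_0|\le\psi(y+x_0-y_0)+|x_0-y_0|,$$
with equality at $y_0$. After translations we may therefore assume that $x_0=0\in E$ and $\psi(0)=w(0)=0$. Since $\psi(x)\geq w(x)\ge-|x|$ near $0$,
$$|\nabla\psi(0)|\le1.\tag{3.2}$$

Adding a small multiple of $|x|^2$ to $\psi$, we find $r,\delta>0$ such that
$$w\le\psi-\delta|x|^2,\qquad\nabla\psi\ne0,\qquad\Delta_p\psi<0\qquad\text{in }\overline B_r.$$
Fix $\theta\in(0,1)$ so close to $1$ that $w<\theta\psi$ on $\partial B_r$.

The functions $w_k=v_k-\operatorname{dist}(\cdot,\Omega_k)$ converge to $w$ locally uniformly. Let $y_k$ minimize $\psi$ over $\overline{\Omega_k}\cap\overline B_r$, and put $t_k=\psi(y_k)$. Since $0\in E$, we have $\limsup t_k\le0$. On the other hand,
$$0\le w_k(y_k)\le t_k-\delta|y_k|^2+o(1).$$
Thus $t_k\to0$ and $y_k\to0$. Because $\nabla\psi\ne0$, we have $y_k\in\partial\Omega_k$ for large $k$.

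For large $k$, the inequality $v_k\le\theta(\psi-t_k)$ holds on $\partial(\Omega_k\cap B_r)$. On $\partial\Omega_k$ it follows from the definition of $t_k$, and on $\overline{\Omega_k}\cap\partial B_r$ from the choice of $\theta$. By comparison, $v_k\le\theta(\psi-t_k)^+$ in $B_r$, with equality at $y_k$.

Now (V1) gives $\theta|\nabla\psi(y_k)|\ge1$. Letting $k\to\infty$ contradicts (3.2). ∎

**Lemma 7.** Suppose that $\operatorname{Lip}(u^+)\le\lambda_+$, and that $a=\inf_{E^+}x\cdot e$ is finite for some unit vector $e$. Then $w_+=x\cdot e-a$.

*Proof.* We may take $e=e_n$ and $a=0$. Then $w_+\le x_n$ in $\{x_n\le0\}$ by definition, and hence everywhere by the Lipschitz bound.

Let $z=x_n-w_+\ge0$. Since $z\le x_n$ on $E^+$, we have $\inf z=0$. Since $w_+$ is $1$-Lipschitz, $z$ is nondecreasing in $x_n$.

By Lemma 6 and (P1), $z$ is a supersolution of a uniformly elliptic equation $\operatorname{div}(A\nabla z)=0$ in $\mathbb R^n$. The weak Harnack inequality [GT, Theorem 8.18] gives
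$$R^{-n}\int_{B_{2R}}z\le C\inf_{B_R}z\longrightarrow0\qquad\text{as }R\to\infty.$$
As $z$ is Lipschitz, it follows that $\sup_{B_{3R/2}}z=o(R)$.

For large $R$ we therefore have $w_+>0$ in $B_{R/2}(Re_n)$, so $z$ solves the equation in that ball. Harnack's inequality gives
$$\sup_{B_{R/8}(Re_n)}z\le CR^{-n}\int_{B_{2R}}z\longrightarrow0.$$
Thus, for each fixed $x$, we have $0\le z(x)\le z(x+Re_n)\to0$. ∎

**Proposition 8.** Suppose that $\operatorname{Lip}(u^\pm)\le\lambda_\pm$ for both signs. Then either $w_+\equiv w_-\equiv0$, or
$$w_+=x\cdot e-a,\qquad w_-=b-x\cdot e$$
for some unit vector $e$ and some $b\le a$.

*Proof.* Since $u^\pm$ vanishes on $E^\mp$, we have $u^\pm/\lambda_\pm\le\operatorname{dist}(\cdot,E^\mp)$. Adding these two inequalities gives $w_+\le-w_-$.

Let $g_R$ be $p$-harmonic in $B_R$ with boundary values $w_+$. By Lemma 6, applied to both phases, $w_+\le g_R\le-w_-$. Along a sequence $R\to\infty$, the functions $g_R$ converge to an entire $p$-harmonic function $\ell$ with
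$$w_+\le\ell\le-w_-.$$
It has at most linear growth, so it is affine by the interior $C^{1,\kappa}$ estimate. Also $\ell\ge0$ on $E^+$ and $\ell\le0$ on $E^-$.

If $\ell$ is constant, then $\ell=0$. Each $w_\pm$ then attains its maximum $0$, and vanishes identically by the strong maximum principle.

Otherwise, put $e=\nabla\ell/|\nabla\ell|$. Apply Lemma 7 to $w_+$ with direction $e$, and to $w_-$ with direction $-e$. The inequality $w_+\le -w_-$ gives $b\le a$. ∎

## 4. Limits with large gradient

Let $\mathcal G$ be the set of locally uniform limits of $L$-Lipschitz solutions in balls $B_{R_k}$ with $R_k\to\infty$. It is closed under rotations, the rescalings $u\mapsto u_{y,r}$, and locally uniform limits.

**Proposition 9.** Let $u\in\mathcal G$, and suppose that $\operatorname{Lip}(u^+)>\lambda_+$ or $\operatorname{Lip}(u^-)>\lambda_-$. Then $u$ is a translate of a two-plane solution.

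*Proof.* Define $\alpha>\lambda_+$ and $\beta>\lambda_-$ by
$$\alpha^p-\lambda_+^p=\beta^p-\lambda_-^p=\max_\pm\big(\operatorname{Lip}(u^\pm)^p-\lambda_\pm^p\big).$$
By symmetry we may assume $\operatorname{Lip}(u^+)=\alpha$. Let $\mathcal G'$ consist of those $U\in\mathcal G$ with $\operatorname{Lip}(U^+)\le\alpha$ and $\operatorname{Lip}(U^-)\le\beta$. Put
$$\omega(U)=\min_{|e|=1}\|U-H_{\alpha,e}\|_{L^\infty(B_1)}.$$

**Step 1.** *If $U\in\mathcal G'$ and $|\nabla U|=\alpha$ at a point of $\{U>0\}$, then $U$ is a translate of some $H_{\alpha,e}$.*

Say $\nabla U=\alpha e_n$ at that point. Near any such point, $\partial_nU$ solves a uniformly elliptic equation and attains its maximum. So $\{\nabla U=\alpha e_n\}$ is open and closed in $\{U>0\}$. The corresponding component of $\{U>0\}$ is therefore a half-space. After a translation, $U=\alpha x_n$ in $\{x_n\ge0\}$.

In $\{x_n<0\}$, the function $U^-$ is $p$-subharmonic and at most $-\beta x_n$. If $U\ne H_{\alpha,e_n}$, then (P2) gives $U\ge\alpha x_n^+-\beta'x_n^-$ near $0$, for some $\beta'\in(0,\beta)$.

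Choose $a\in(\lambda_+,\alpha)$ and $b\in(\beta',\beta)$ with $a^p-b^p>\lambda_+^p-\lambda_-^p$. Set
$$g(s)=s^+/a-s^-/b,\qquad\varphi=x_n+Nx_n^2-|x'|^2.$$
Near $0$ we have $g(U)\ge x_n+c|x_n|$ with $c>0$. Hence $g(U)-\varphi$ has a strict local minimum at $0$.

Let $U_k\to U$ be solutions. Then $g(U_k)-\varphi$ has a local minimum, with value $t_k$, at points $x_k\to0$. Equivalently, $a(\varphi+t_k)^+-b(\varphi+t_k)^-$ touches $U_k$ from below at $x_k$. Since $\Delta_p\varphi>0$ near $0$, we must have $U_k(x_k)=0$, and so $x_k\in\partial\{U_k>0\}$. As $|\nabla\varphi(x_k)|\to1$, both alternatives in (V2) fail for large $k$. This is a contradiction.

**Step 2.** *There are $\varepsilon_1,c,C>0$, depending also on $\alpha$, such that every $U$ in*
$$\mathcal F=\{U\in\mathcal G':U(0)=0,\ \omega(U)\le\varepsilon_1\}$$
*has the following properties in $B_c$. The set $\{U=0\}$ is a $C^2$ graph separating the phases. On each side, $U$ is $C^2$ up to this graph, with $|\nabla U|\ge c$ and $|D^2U|\le C$. On the graph, $|\nabla U^+|^p-|\nabla U^-|^p=\alpha^p-\beta^p$.*

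Apply Lemma 4 to solutions $U_k\to U$. If $\varepsilon_1$ is small, (2.1) gives $|\nabla U_k^\pm|>\lambda_\pm$. So all their free boundary points in $B_{1/2}$ are two-phase points. Lemma 5 then gives uniform $C^3$ bounds for their hodograph transforms, and we pass to the limit.

In particular, $|U^+(x)-(x\cdot\nabla U^+(0))^+|\le C|x|^2$ near $0$, uniformly on $\mathcal F$. Thus $U\mapsto\nabla U^+(0)$ is continuous on $\mathcal F$ under locally uniform convergence.

**Step 3.** *If $U\in\mathcal F$ and $|\nabla U^+(0)|=\alpha$, then $\omega(U)=0$.*

Say $\nabla U^+(0)=\alpha e_n$. Write $0^\pm$ for limits at $0$ from the two phases. By Step 2, $\partial_nU(0^-)=\beta$. Since $\partial_nU\le\beta$ in the negative phase, $\partial_{nn}U(0^-)\ge0$.

Suppose $\omega(U)>0$. Step 1 gives $\partial_nU<\alpha$ in the positive phase. Hopf's lemma for $\partial_nU$ then gives $\partial_{nn}U(0^+)<0$.

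But the equation $\Delta_pU=0$ yields
$$(p-1)\partial_{nn}U(0^+)=-\alpha\mathcal H,\qquad(p-1)\partial_{nn}U(0^-)=-\beta\mathcal H.$$
Here $\mathcal H=\operatorname{div}(\nabla U/|\nabla U|)(0^\pm)$ is the mean curvature of $\{U=0\}$ at $0$, which is the same from both sides. So the two second derivatives have the same sign, a contradiction.

**Step 4.** The function $u$ has a zero, since positive entire $p$-harmonic functions are constant. Choose $x_k\in\{u>0\}$ with $|\nabla u(x_k)|\to\alpha$. Let $y_k$ be a zero of $u$ nearest to $x_k$, and put $s_k=|x_k-y_k|$.

Along a subsequence, $u_{y_k,s_k}\to U\in\mathcal G'$ and $(x_k-y_k)/s_k\to\bar x$. The limit $U$ is nonnegative and $p$-harmonic in $B_1(\bar x)$, and $|\nabla U(\bar x)|=\alpha$. Hence $U(\bar x)>0$, and Step 1 gives $U=H_{\alpha,e}$. By Step 2,
$$\omega(u_{y_k,s_k})\to0,\qquad|\nabla u^+(y_k)|\to\alpha.$$

Suppose that for infinitely many $k$ there is $r_k>0$ with $\omega(u_{y_k,r_k})=\varepsilon_1$. A subsequential limit $V\in\mathcal F$ of these rescalings has $\omega(V)=\varepsilon_1$ and $|\nabla V^+(0)|=\alpha$. This contradicts Step 3.

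By continuity in $r$, there is therefore a $k$ with $\omega(u_{y_k,r})<\varepsilon_1$ for all $r>0$. Step 2 gives $|D^2u|\le C/r$ in $B_{cr}(y_k)\cap\{u\ne0\}$. Letting $r\to\infty$, we get $D^2u=0$ in $\{u\neq0\}$.

Each component of $\{u>0\}$ is thus a half-space on which $u$ is affine, and there are at most two components. So $|\nabla u|$ attains the value $\alpha$ in $\{u>0\}$, and Step 1 finishes the proof. ∎

## 5. Proof of Theorem 1, and flatness

**Proposition 10.** Whenever (3.1) holds, $u$ has the form stated in Theorem 1, with $E^+=\{x\cdot e\ge a\}$ and $E^-=\{x\cdot e\le b\}$.

*Proof.* In the case of Proposition 9, the sets $E^\pm$ are determined by the inclusions $\{u^\pm>0\}\subset E^\pm\subset\{u^\mp=0\}$. In the case of Proposition 8, we have $u^\pm=\lambda_\pm(w_\pm)^+$ and $E^\pm=\{w_\pm\ge0\}$. So it only remains to exclude the degenerate case
$$u\equiv0,\qquad E^+=E^-=\mathbb R^n.\tag{5.1}$$

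For a sign-changing $L$-Lipschitz solution, put $d=\max_\pm\operatorname{dist}(\cdot,\Omega^\pm)$. We claim that there is $R$, independent of the solution, such that
$$\max_{\overline B_{2d(x)}(x)}d\ge2d(x)\tag{5.2}$$
whenever $d(x)>0$ and $B_{Rd(x)}(x)$ lies in the domain.

If not, rescale a sequence of counterexamples with $R\to\infty$ so that $x=0$ and $d(0)=1$. Pass to a limit as in (3.1). The limit of the functions $d$ equals $1$ at the origin, so (5.1) does not hold for this sequence. That limit is therefore $\max\{(a-x\cdot e)^+,(x\cdot e-b)^+\}$, whose maximum on $\overline B_2$ is $3$. This contradiction proves (5.2).

Now suppose (5.1) holds, so that the functions $d_k$ associated with $u_k$ tend to $0$ locally uniformly. Take $k$ so large that $R_k>R+5$ and $d_k<1$ in $B_5$. Choose $x_0\in\Omega_k^+\cap B_1$; then $d_k(x_0)>0$. By (5.2), choose successively $x_{j+1}$ with
$$|x_{j+1}-x_j|\le2d_k(x_j),\qquad d_k(x_{j+1})\ge2d_k(x_j).$$
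Inductively $|x_{j+1}-x_0|\le4d_k(x_j)<4$, so all these points lie in $B_5$. But $d_k(x_j)\to\infty$, a contradiction. ∎

Theorem 1 follows by taking $u_k=u$.

**Corollary 11.** Given $L$ and $\varepsilon>0$, the following holds for all sufficiently small $r$. If an $L$-Lipschitz solution in $B_1$ takes both signs in $B_{r^2}$, then $\|u_{0,r}-H_{\alpha,e}\|_{L^\infty(B_1)}\le\varepsilon$ for some two-plane solution with $\alpha\le L$.

*Proof.* Otherwise, apply Proposition 10 to a subsequence of rescaled counterexamples with $r\to0$. In the limit $0\in E^+\cap E^-$, so $a=b=0$. The limit is then a two-plane solution, a contradiction. ∎

## 6. Proof of Theorem 2

To reach the exponent $1/2$ we use a discrete perturbation of Almgren's frequency formula.

**Lemma 12.** Let $s\in C^1(\overline{B_1^+})$, and let $q$ and $\tau$ be continuous, with
$$\int_{B_1^+}(\nabla s+q)\cdot\nabla\zeta=\int_{B_1'}\tau\zeta\qquad\text{for all }\zeta\in C_c^\infty(B_1).$$
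Assume that either

1. $\tau\equiv0$, or
2. $s\ge0$, $\tau\ge0$ and $s\tau=0$ on $B_1'$.

Assume also that $|s|\le M$, that $|q(X)|\le M|X|^{3/4}$, and that $s(X)=O(|X|^{1+\gamma})$ for every $\gamma<1/2$. Then
$$\int_{B_r^+}s^2\le C(n,M)\,r^{n+3}\qquad\text{for }0<r\le1.$$

*Proof.* For a function $g$, put
$$m_g(\rho)=\Big(\rho^{-n-2}\int_{\partial B_\rho\cap\{x_n>0\}}g^2\Big)^{1/2}.$$
Fix $r<1$. Let $\bar s$ minimize the Dirichlet integral in $B_r^+$ among functions equal to $s$ on the spherical part of the boundary. In case 2, impose also $\bar s\ge0$ on $B_r'$. In both cases,
$$\int_{B_r^+}(\nabla s+q)\cdot\nabla(\bar s-s)\ge0,\qquad\int_{B_r^+}\nabla\bar s\cdot\nabla(s-\bar s)\ge0.$$
Adding these gives $\|\nabla(s-\bar s)\|_{L^2(B_r^+)}\le\|q\|_{L^2(B_r^+)}$. By the Poincaré and trace inequalities,
$$|m_s(\rho)-m_{\bar s}(\rho)|\le CMr^{1/4}\qquad\text{for }r/4\le\rho\le r.$$

The even reflection of $\bar s$ is harmonic or solves the Signorini problem. Its Almgren frequency is therefore nondecreasing [ACS]. Equivalently, $\log m_{\bar s}$ is convex in $\log\rho$, unless $\bar s\equiv0$. In either case,
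$$m_{\bar s}(r/2)^2\le m_{\bar s}(r)\,m_{\bar s}(r/4).$$
Let $b(r)=\log\max(m_s(r),1)$. Since $\log\max(\cdot,1)$ is $1$-Lipschitz,
$$2b(r/2)\le b(r)+b(r/4)+CMr^{1/4}.$$

Fix $r_*\in[1/2,1)$, and set $b_j=b(2^{-j}r_*)$ and $\delta_j=b_{j+1}-b_j$. Summing the last inequality gives
$$\delta_j\le\delta_i+CM2^{-j/4}\qquad\text{for all }i\ge j.$$
The growth assumption on $s$ implies $b_i=o(i)$, so $\liminf_i\delta_i\le0$. Hence $\delta_j\le CM2^{-j/4}$, and $b_j\le b_0+CM$. Thus $m_s\le C(n,M)$ on $(0,1)$, and integration proves the lemma. ∎

*Proof of Theorem 2.* By Corollary 11 and scaling, it suffices to prove the estimates in a ball of fixed radius when $u$ satisfies the hypotheses of Lemma 4 with $\gamma=3/8$ and $\varepsilon$ small. Let $h_\pm$ be its hodograph transforms, and set
$$\Sigma=\{X\in B'_{1/8}:\sigma(X)=0,\ h_+(X)+h_-(X)=0\}.$$

**Step 1: growth at $\Sigma$.** Let $Y\in\Sigma\cap B'_{1/16}$. Let $\ell_\pm$ be the first-order Taylor polynomials of $h_\pm$ at $Y$, and put $\xi_\pm=\nabla\ell_\pm$ and $g_\pm=h_\pm-\ell_\pm$. We claim that
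$$\int_{B_r^+(Y)}g_\pm^2\le Cr^{n+3}\qquad\text{for }r\le1/16.\tag{6.1}$$

By (2.2), $|\nabla g_\pm(X)|\le C|X-Y|^{3/8}$. We may also apply Lemma 4 with any $\gamma<1/2$, at a sufficiently small scale around the two-phase point corresponding to $Y$. Hence $g_\pm(X)=O(|X-Y|^{1+\gamma})$ for every $\gamma<1/2$.

The restriction of $h_++h_-$ to $\{t=0\}$ has a minimum at $Y$, so $\xi_-'=-\xi_+'$. Since $\sigma(Y)=0$, we have $F_n(\xi_\pm)=0$, that is, $(\xi_\pm)_n=\sqrt{1+|\xi_\pm'|^2}$. Thus
$$\xi_-=\mathcal R\xi_+,\qquad\mathcal R=\operatorname{diag}(-1,\dots,-1,1).$$
Moreover, $(\ell_+,\ell_-)$ solves (2.3) and satisfies both alternatives of Lemma 5.

Because $F\circ\mathcal R=F$, the matrices $A_\pm=D^2F(\xi_\pm)$ satisfy $A_-=\mathcal RA_+\mathcal R$. Choose $T_+$ upper triangular with positive diagonal such that $T_+T_+^{\mathsf T}=A_+$. Put $T_-=\mathcal RT_+\mathcal R$, so that $T_-T_-^{\mathsf T}=A_-$. Both maps preserve the upper half-space. They agree on $\{t=0\}$ and have the same determinant.

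Set $\tilde g_\pm(Z)=g_\pm(Y+T_\pm Z)$. We have
$$DF(\nabla h_\pm)=DF(\xi_\pm)+A_\pm\nabla g_\pm+O(|\nabla g_\pm|^2).$$
In a half-ball of fixed radius, (2.3) therefore gives, for test functions $\zeta$ vanishing near its spherical boundary,
$$\lambda_\pm^p\int_{\{t>0\}}(\nabla\tilde g_\pm+q_\pm)\cdot\nabla\zeta=\int_{\{t=0\}}\tilde\sigma\zeta,\qquad|q_\pm(Z)|\le C|Z|^{3/4}.$$
Here $\tilde\sigma(Z)=\sigma(Y+T_+Z)/(T_+)_{nn}$ is the same for both signs.

After a fixed dilation, $\lambda_+^p\tilde g_+-\lambda_-^p\tilde g_-$ satisfies case 1 of Lemma 12, and $\tilde g_++\tilde g_-$ satisfies case 2. The constant $M$ is independent of $u$ and $Y$. This proves (6.1).

**Step 2: second derivatives.** Let $X=(x',t)\in B^+_{1/32}$ and $d=\min(\operatorname{dist}(X,\Sigma),1/32)$. Note that $d\ge t$.

If $t\ge d/4$, apply the interior version of Lemma 5 in $B_{d/4}(X)$. If $t<d/4$, use instead the half-ball $B^+_{3d/4}((x',0))\subset B_d(X)$. Its flat part is connected and misses $\Sigma$, so it is covered by the disjoint open sets $\{\sigma>0\}$ and $\{h_++h_->0\}$. It therefore lies in one of them, and Lemma 5 applies.

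If $d=1/32$, the first estimate of Lemma 5 gives $|D^2h_\pm(X)|\le C$. Otherwise, use the second estimate with the Taylor polynomials at a nearest point $Y\in\Sigma$, together with (6.1) for $r=2d$. In all cases,
$$|D^2h_\pm(X)|\le Cd^{-1/2}\le Ct^{-1/2}.$$

For $X_1,X_2\in B^+_{1/100}$ and $s=|X_1-X_2|$, integrate this bound along the polygonal path through $X_1$, $X_1+se_n$, $X_2+se_n$, $X_2$. This gives
$$|\nabla h_\pm(X_1)-\nabla h_\pm(X_2)|\le Cs^{1/2}.$$
Restricting to $t=0$ gives the estimate for $f_\pm$. Inverting the hodograph transforms gives the estimate for $\nabla u$. ∎

## 7. Proof of Theorem 3

It suffices to construct a planar profile and extend it constantly in the other variables. We use the classical Chaplygin variables, in which the gradient is $e^{\tau+i\theta}$. For $p=2$, cusps were constructed by conformal methods in [DSV2].

**Construction.** Let $k(\tau)=\int_0^\tau e^{(2-p)s}ds$. On the quadrant $\tau,\theta\ge0$, define
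$$V=\theta k(\tau),\qquad\Psi=\int_0^\tau e^{(p-2)s}k(s)\,ds-\frac{\theta^2}{2(p-1)}.$$
Along each level set of $V$, the function $\Psi$ runs strictly monotonically through $\mathbb R$. The map $(V,\Psi)$ is also proper. It is therefore a homeomorphism onto the half-plane $\{V\ge0\}$. Its Jacobian is nonzero away from the origin.

Consider the complex one-form
$$dz=e^{i\theta}\big(e^{-\tau}dV+ie^{(1-p)\tau}d\Psi\big).\tag{7.1}$$
It is closed: the $\theta$-derivative of its $d\tau$ coefficient and the $\tau$-derivative of its $d\theta$ coefficient both equal
$$e^{i\theta}\big((1+i\theta)e^{(1-p)\tau}-e^{-\tau}k\big).$$
Let $z$ be its primitive vanishing at the origin, and write $z=x_n+ix_1$.

By (7.1), $z$ is a $C^1$ function of $(V,\Psi)$ on the closed half-plane, and $dz=dV+i\,d\Psi$ at the origin. So it can be inverted near $0$, on a region $\{x_n\ge f(x_1)\}$. In complex notation, (7.1) gives
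$$\nabla V=e^{\tau+i\theta},\qquad\nabla\Psi=i|\nabla V|^{p-2}\nabla V.$$
Hence $\Delta_pV=0$. The boundary $\{V=0\}$ has two parts.

* The side $\theta=0$ maps to $\{x_n=0,\ x_1\ge0\}$. There $|\nabla V|=e^\tau\ge1$.
* On the side $\tau=0$ we have $|\nabla V|=1$ and $dz=-i\theta e^{i\theta}d\theta/(p-1)$. Thus $x_n\sim\theta^3/(3(p-1))$ and $x_1\sim-\theta^2/(2(p-1))$.

So $f(x_1)=(c+o(1))(x_1^-)^{3/2}$ with $c>0$. Let $u$ be odd in $x_n$, equal to $V$ for $x_n>f(x_1)$, and equal to $0$ for $|x_n|\le f(x_1)$.

**Minimality.** Let $B\subset\mathbb R^n$ be a small ball centered at $0$, and let $h$ be the hodograph transform of $u^+$. Define functions of $(x',t)$ by
$$\xi=\nabla u^+(x',h(x',t)),\qquad P=p|\xi|^{p-2}\xi,\qquad S=(p-1)(1-|\xi|^p).$$
Then $DF(\nabla h)=(-P',S)$, so $\operatorname{div}_{x'}P'=\partial_tS$. The function $\sigma(x')=-S(x',0)$ is nonnegative and vanishes for $x_1\le0$. In particular, it vanishes almost everywhere on $\{u=0\}$.

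For $w\in W^{1,p}(B)$ with $0\le w\le\sup_Bu$, put
$$I(w)=\int_{\{w>0\}}\big(P(x',w)\cdot\nabla w+S(x',w)-S(x',0)\big)\,dx.$$
This depends only on the trace of $w$, because
$$I(w)=\lim_{\varepsilon\downarrow0}\int_B\operatorname{div}\Big(\int_\varepsilon^{\max(w(x),\varepsilon)}P(x',t)\,dt\Big)dx.$$
By convexity, $|\nabla w|^p+p-1\ge P(x',w)\cdot\nabla w+S(x',w)$. Therefore
$$J(w)\ge I(w)-\int_{\{w>0\}}\sigma(x')\,dx,$$
with equality for $w=u^+$.

Now let $v\in u+W_0^{1,p}(B)$. Truncation does not increase $J$, so we may assume $|v|\le\sup_Bu$. Both $v^+$ and $v^-(x',-x_n)$ have the trace of $u^+$. Applying the last inequality to them gives
$$J(v)\ge2I(u^+)-\int_{\{v\ne0\}}\sigma\ \ge\ 2I(u^+)-\int_B\sigma=J(u).$$
Thus $u$ is a minimizer in $B$. ∎
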